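# The Lang–Trotter conjecture on primitive points for Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi$ be a Drinfeld module of generic characteristic over a global function field, and let $a$ be a non-torsion point. We prove that the primes modulo which $a$ generates the reduction of $\varphi$ have the predicted density, with a power-saving error term, and we give a criterion for the density to be positive. There is no restriction on the rank, the endomorphism ring or the constant field.

## 1. Introduction

Let $A=\mathbb F_q[t]$, of characteristic $p$, and let $k=\overline{\mathbb F}_q$. Let $K\supset \mathbb F_q$ be a global function field. Let $\varphi$ be a Drinfeld $A$-module over $K$ of rank $r\ge1$ and generic characteristic:
$$\varphi_t=T+g_1\tau+\dots+g_r\tau^r,\qquad g_r\ne0,\quad T\text{ transcendental over }\mathbb F_q .$$
Let $\Gamma\subset\varphi(K)$ be a finitely generated submodule containing a non-torsion point $a$. The main case is $\Gamma=Aa$.

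A prime $\mathfrak p$ of $K$ is *good* if $T$, the $g_i$, $g_r^{-1}$ and $\Gamma$ are integral at $\mathfrak p$. A good prime is *primitive* if the reduction $\Gamma_{\mathfrak p}$ of $\Gamma$ is all of $\varphi(\mathbb F_{\mathfrak p})$.

Lang and Trotter [LT] conjectured an elliptic analogue of Artin's primitive root conjecture. Its Drinfeld module version (see [Tw]) says that the primitive primes have the density predicted by Chebotarev's theorem.

### Previous results

For elliptic curves, Gupta and Murty [GM] obtained results under GRH for CM curves and for subgroups of large rank. For Drinfeld modules the following cases were known.

* Rank one: Hsu [Hs] and Hsu–Yu [HY], extended in [KT2].
* Rank two with complex multiplication: Tweedle [Tw] and Kuo–Tweedle [KT2].
* Submodules $\Gamma$ whose rank is large in terms of $r$: Kuo–Tweedle [KT1].

To my knowledge, the conjecture for a single point was open for every $\varphi$ of rank $r\geq2$ with $\operatorname{End}_{\overline K}\varphi=A$.

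On the related cyclicity problem, Kuo–Liu [KL], Cojocaru–Shulman [CS] and Jha–Saha–Vatwani [JSV] count the primes for which $\varphi(\mathbb F_{\mathfrak p})$ has at most $r-1$ cyclic factors. This is cyclicity only when $r=2$.

### New results

Throughout, $m\in A$ is monic, $\ell\in A$ is a monic prime, $|m|=q^{\deg m}$ and $\mathbb F_\ell=A/\ell$. Put $\deg\mathfrak p=[\mathbb F_{\mathfrak p}:\mathbb F_q]$, and let $\pi_K(n)$ count the primes of degree $n$. The integer $n$ is always a multiple of the degree of the constant field of $K$.

In $G_K=\operatorname{Gal}(K^{\rm sep}/K)$ define the Lang–Trotter sets
$$\mathcal B_\ell=\{\gamma:(\gamma-1)\varphi_\ell^{-1}(\Gamma)\ne\varphi[\ell]\},\qquad \mathcal B_m=\bigcap_{\ell\mid m}\mathcal B_\ell .$$
Let $\Pr$ be the Haar probability measure on $G_K$. Let $\Pr_n$ be the invariant probability measure on the coset of elements acting on $k$ by $x\mapsto x^{q^n}$. Set
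$$\delta=\sum_m\mu(m)\Pr(\mathcal B_m),\qquad \delta(n)=\sum_m\mu(m)\Pr\nolimits_n(\mathcal B_m).$$

**Theorem 1.** These series converge absolutely, and $\delta(n)$ is periodic in $n$ with mean $\delta$. There is $\eta>0$ such that
$$\#\{\mathfrak p\text{ primitive}:\deg\mathfrak p=n\}=\delta(n)\,\pi_K(n)+O\big(q^{(1-\eta)n}\big).$$
In particular, the primitive primes have Dirichlet density $\delta$.

This covers Drinfeld modules over any coefficient ring $A'$. Indeed, for nonconstant $t\in A'$, a finitely generated $A'$-module is a finitely generated $\mathbb F_q[t]$-module.

**Theorem 2.**

(a) There is a finite set $\Sigma$ of primes of $A$ for which the following are equivalent: $\delta>0$; there are infinitely many primitive primes; $G_K\neq\bigcup_{\ell\in\Sigma}\mathcal B_\ell$.

(b) Suppose there is one primitive prime $\mathfrak p$ with $v_{\mathfrak p}(\ell(T))=1$ for some $\ell$ with $|\ell|>2$. Then $\delta>0$.

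**Example.** Let $q>2$ and $K=\mathbb F_q(T)$. Let $g_1,\dots,g_r,a\in\mathbb F_q[T]$, with $a$ non-torsion and $T^q-T\nmid ag_r$. Some good prime of degree one does not divide $a$, and such a prime is primitive. So $a$ generates $\varphi(\mathbb F_{\mathfrak p})$ for a positive density of primes.

**Theorem 3.** In every rank, Theorem 1 also holds for the primes with $\varphi(\mathbb F_{\mathfrak p})$ cyclic, with $\mathcal B_\ell$ replaced by $\{\gamma:\dim_{\mathbb F_\ell}\varphi[\ell]/(\gamma-1)\varphi[\ell]\ge2\}$.

Say that $\ell$ *divides the index of $a$ at $\mathfrak p$* if $\varphi(\mathbb F_{\mathfrak p})\neq Aa+\ell\varphi(\mathbb F_{\mathfrak p})$. The main work is the following estimate.

**Theorem 4.** There is $\eta_0>0$ with the following property. For $1\le y\le n$, the number of good primes of degree $n$ at which some $\ell$ with $\deg\ell\ge y$ divides the index of $a$ is $O(q^{n-\eta_0y})$.

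### Method

Following Cojocaru and Shulman [CS], we treat small moduli by Chebotarev's theorem and the open image theorem. For large moduli our argument resembles theirs: they replace the Galois condition by *two* simultaneous congruences on polynomial invariants of Frobenius, and count solutions on average over the modulus.

Their congruences come from the characteristic polynomial and the Weil pairing. Ours come from two coprime combinations of minors of the Frobenius matrix of Anderson's motive [An], extended by $a$.

We count the solutions with an auxiliary polynomial, as in the Stepanov–Bombieri method [Bo]. For a parameter $H$, the two congruences yield a polynomial in $t$ of degree $O(nH)$ and height $O(q^n/H^2)$ whose reduction is divisible by every large prime factor of the index. A resultant argument bounds the total degree of the offending primes by the product $O(nq^n/H)$. One congruence alone would give no saving. To show that the polynomial does not vanish, we use the stable-ideal method of Nesterenko and Nishioka (see [Ni]).

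Implied constants depend only on $K,\varphi,\Gamma,a$ and on choices fixed once and for all.

## 2. Galois groups

The ring $E=\operatorname{End}_{\overline K}\varphi$ is a commutative domain, finite and free over $A$. Its elements are defined over a finite Galois extension $L/K$ [Go, §4.7]. Put $\Lambda=E^{r/\operatorname{rank}_AE}$ and identify $\Lambda$ with $A^r$. Then $\mathcal A=\operatorname{End}_E\Lambda$ is an $A$-direct summand of $\operatorname{Mat}_r(A)$. For an $A$-algebra $R$ put
$$\mathbb M(R)=\left\{\begin{pmatrix}h&v\\0&1\end{pmatrix}:h\in\mathcal A\otimes_AR,\ v\in R^r\right\}.$$
This is an affine space closed under multiplication. Its coordinates $z_1,\dots,z_\nu$ are fixed $A$-linear forms in the matrix entries. We write $z$ both for the coordinates and for the matrix. Let $G(R)$ be the group of invertible elements of $\mathbb M(R)$.

We use three known results.

* For almost all $\ell$, the order $E$ is maximal at $\ell$, and $\varphi[\ell]\cong\Lambda/\ell\Lambda$ as $E$-modules. This holds because $\varphi$ is isogenous to a Drinfeld module over the maximal order [Go, §4.7].
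* The image of $G_L$ on the adelic Tate module is open in the centralizer of $E$ (Pink–Rütsche [PR, Theorem 0.2]).
* The module $\varphi(L)$ is the direct sum of a finite module and a free module (Poonen [Po]). Hence there is a nonzero $d_0\in A$ such that $d_0b\in Ea$ whenever $b\in\varphi(L)$ has a nonzero $A$-multiple in $Ea$ or is torsion.

Let $\Sigma$ be a finite set of primes containing the exceptions to the first statement, the divisors of $d_0$, and all $\ell$ with $|\ell|\le r+1$. Take it so large that
$$\text{the image of }G_L\text{ in }\prod_\ell\operatorname{Aut}\varphi[\ell]\text{ contains }\prod_{\ell\notin\Sigma}\operatorname{Aut}_E\varphi[\ell].\tag{1}$$
Put $K_m=K(\varphi_m^{-1}(\Gamma))$.

**Lemma 5.** The compositum of $L$ and all the $K_m$ has a finite constant field $\mathbb F_{q^{n_0}}$.

*Proof.* Take a place $v$ of $L$ with $v(T)<0$, and use the analytic uniformization of $\varphi$ at $v$. The period lattice and logarithms of generators of $\Gamma$ generate a finite extension of $L_v$. The exponential maps this extension into itself, so it contains every $K_m$. Its residue field is finite. ∎

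Consequently $\Pr_n(\mathcal B_m)$ depends only on $n$ modulo $n_0$, has mean $\Pr(\mathcal B_m)$, and is at most $n_0\Pr(\mathcal B_m)$.

For squarefree $m$ prime to $\Sigma$, fix an $E$-isomorphism $\Lambda/m\Lambda\cong\varphi[m]$ and a point $b_m$ with $\varphi_m(b_m)=a$. The affine action of $G_L$ on $b_m+\varphi[m]$ gives a homomorphism $\rho_m:G_L\to G(A/m)$. The next lemma is standard Kummer theory; compare [Pi].

**Lemma 6.** The map $\rho_m$ is surjective.

*Proof.* The linear part is surjective by (1). The group $\operatorname{Aut}_E\varphi[m]$ additively spans $\operatorname{End}_E\varphi[m]$, because the residue fields of $E/m$ have more than two elements. So the translations in the image form $\mathfrak a\varphi[m]$ for some ideal $\mathfrak a\supset mE$.

Suppose that $\mathfrak a$ lies in a maximal ideal $\lambda$. Then $G_L$ acts on $(b_m+\varphi[m])/\lambda\varphi[m]$ through its linear part. A scalar $c$ with $c,c-1\in(A/m)^\times$ is central and has exactly one fixed point. That point is therefore fixed by $G_L$. Let $b$ represent it.

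Choose $\beta\in E\setminus mE$ with $\beta\lambda\subset mE$. Then $\beta b\in L$ and $m\beta b=\beta a$, so $d_0\beta b=\beta'a$ for some $\beta'\in E$. Multiplying by $m$ gives $d_0\beta=m\beta'$, since $a$ is non-torsion. As $d_0$ is prime to $m$, this forces $\beta\in mE$, a contradiction. ∎

**Lemma 7.**

(a) For squarefree $m$, both $\Pr(\mathcal B_m)$ and $\Pr_n(\mathcal B_m)$ are $O(|m|^{-3/2})$.

(b) Let $A\to\Omega$ be a homomorphism to an algebraically closed field, with kernel $0$ or $(\ell)$ for some $\ell\notin\Sigma$. Let $J\in\operatorname{GL}_{r+1}(\Omega)$ have last row $(0,\dots,0,1)$. Then $\{z\in\mathbb M(\Omega):\operatorname{rank}(Jz-1)<r\}$ has codimension at least $2$.

*Proof.* (a) We may take $\Gamma=Aa$, since this only enlarges $\mathcal B_\ell$. Let $\gamma$ run over a coset of $G_L$. By Lemma 6, the pairs $(\gamma|_{\varphi[\ell]},\gamma b_\ell-b_\ell)$ for $\ell\notin\Sigma$ are independent. Each is uniformly distributed on the product of a coset of $\operatorname{Aut}_E\varphi[\ell]$ with $\varphi[\ell]$.

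The ring $E/\ell$ is a principal ideal ring with at most $2^r$ ideals. So $\operatorname{Aut}_E\varphi[\ell]$ has at most $2^r$ orbits on $\varphi[\ell]$. A given vector is fixed by $\gamma$ with probability at most the reciprocal of the size of its orbit. Hence the mean number of fixed vectors is at most $2^r$, and $\gamma-1$ has corank at least $j$ with probability at most $2^r|\ell|^{-j}$.

If $\gamma\in\mathcal B_\ell$, then either the corank is at least $2$, or it is $1$ and $\gamma b_\ell-b_\ell\in(\gamma-1)\varphi[\ell]$. This has probability at most $2^{r+1}|\ell|^{-2}$. Now multiply over the primes $\ell\mid m$ outside $\Sigma$.

(b) The ring $E\otimes_A\Omega$ is a product of rings $\Omega[\epsilon]/(\epsilon^j)$. For kernel $(\ell)$ this follows from maximality at $\ell$. For kernel $0$ it follows because every finite extension of $\mathbb F_q(t)$ is simple. So this ring has finitely many ideals.

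Let $J_0$ be the upper left $r\times r$ block of $J$, and consider the pairs $(h,w)\in\mathcal A_\Omega\times\Lambda_\Omega$ with $J_0hw=w$. If the coordinates of $w$ over $E\otimes\Omega$ generate the ideal $\mathfrak a$, then $w\in\mathfrak a\Lambda_\Omega=\mathcal A_\Omega w$. The corresponding $h$, if any exist, form an affine subspace of codimension $\dim\mathfrak a\Lambda_\Omega$. Thus the set of pairs has dimension at most $\dim\mathcal A_\Omega$.

It follows that $J_0h-1$ has corank at least $j$ only in codimension at least $j$. Where the corank is exactly $1$, the condition $\operatorname{rank}(Jz-1)<r$ also confines $v$ to an affine hyperplane. ∎

## 3. Frobenius matrices

Let $\sigma$ raise coefficients to the $q$-th power and fix $t$. Let $N$ be the $r\times r$ companion matrix with ones on the superdiagonal and last row
$$g_r^{-1}(t-T,-g_1,\dots,-g_{r-1}).$$
Put
$$M=\begin{pmatrix}N&(0,\dots,0,a/g_r)^{\mathsf T}\\0&1\end{pmatrix},\qquad F_j=\sigma^{j-1}(M)\cdots\sigma(M)M .$$
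Then $\det M=\pm(t-T)/g_r$. For a constant $c$,
$$\varphi_t(w)=tw+ac\quad\Longrightarrow\quad\sigma W=MW,\quad\text{where }W=(w,\sigma w,\dots,\sigma^{r-1}w,c)^{\mathsf T}.\tag{2}$$
We write $f(x,\theta)$ for the result of applying a homomorphism $x$ to the coefficients of $f$ and putting $t=\theta$.

**Lemma 8.** Let $\mathfrak p$ be a good prime of degree $n$, and let $x:\mathbb F_{\mathfrak p}\to k$ be an $\mathbb F_q$-embedding. If $\ell$ divides the index of $a$ at $\mathfrak p$, then $\operatorname{rank}(F_n(x,\theta)-1)<r$ for every root $\theta$ of $\ell$.

*Proof.* By hypothesis, the $k$-linear map
$$(\mathbb F_{\mathfrak p}\otimes_{\mathbb F_q}k)\oplus k\to\mathbb F_{\mathfrak p}\otimes_{\mathbb F_q}k,\qquad(w,c)\mapsto\varphi_t(w)-\theta w-a\otimes c$$
is not surjective. So its kernel has dimension at least $2$.

Identify $w$ with the $n$-periodic sequence $w_i=(x\sigma^i\otimes1)(w)$. For $(w,c)$ in the kernel, the vectors $W_i=(w_i,\dots,w_{i+r-1},c)^{\mathsf T}$ satisfy $W_{i+1}=(\sigma^iM)(x,\theta)W_i$. Hence $(w,c)\mapsto W_0$ embeds the kernel in $\ker(F_n(x,\theta)-1)$. ∎

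The next lemma takes the endomorphisms into account. When $E=A$ one can take $L=K$ and $S=1$.

**Lemma 9.** There is a matrix $S=\operatorname{diag}(S_0,1)$ over $L[t]$, with $d=\det S\neq0$, such that $\sigma(S)^{-1}MS\in G(L(t))$.

*Proof.* Let $t$ act on $L\{\tau\}$ by right multiplication by $\varphi_t$. Then $\mathbf e=(1,\tau,\dots,\tau^{r-1})^{\mathsf T}$ is an $L[t]$-basis, and $\tau\mathbf e=N\mathbf e$. For $\beta\in E$ define a matrix $R_\beta$ by $\mathbf e\beta=R_\beta\mathbf e$. Then $\sigma(R_\beta)N=NR_\beta$.

The $R_\beta$ make $L(t)^r$ a module over $\mathcal E=E\otimes_AL(t)$. This finite $L(t)$-algebra is a localization of the reduced ring $E\otimes_{\mathbb F_q}L$, so it is a product of fields. The $\sigma$-invariants of $\mathcal E$ form the field $\operatorname{Frac}E$, so $\sigma$ permutes the factors transitively.

The semilinear map $N^{-1}\sigma$ commutes with $E$ and takes bases to bases. Hence the components of $L(t)^r$ all have the same dimension over $L(t)$. The same is true of the factors of $\mathcal E$. Therefore $L(t)^r$ is free over $\mathcal E$.

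Choose an $\mathcal E$-isomorphism $S_0:\Lambda\otimes_AL(t)\to L(t)^r$ and clear denominators. Then $\sigma(S_0)^{-1}NS_0$ commutes with $E$, as required. ∎

Put
$$\widetilde F_j=\sigma^j(S)^{-1}F_jS\in G(L(t)).$$
Enlarge $\Sigma$ so that it contains every $\ell$ not coprime to $d$.

**Sizes.** Fix a separating element $u\in L$. Let $\mathcal O\subset L$ be the ring of functions regular outside a finite, nonempty, $\operatorname{Gal}(L/K)$-stable set of places. Take the set so large that $\mathcal O$ is étale over $\mathbb F_q[u]$ and contains $T$, $a$, the $g_i$, $g_r^{-1}$, the coefficients of $S$, and the inverse of the leading coefficient of $d$.

Fix a Galois-stable effective divisor $D_\infty$ of large degree whose support is that set. The *size* $\|c\|$ of $c\in\mathcal O$ is the least $j\ge1$ with $c\in H^0(jD_\infty)$. The size of a polynomial is the largest size of a coefficient. Size is Galois invariant, and
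$$\|c+c'\|\le\max(\|c\|,\|c'\|),\qquad\|cc'\|\le\|c\|+\|c'\|,\qquad\|c\|\le\|\sigma c\|\le q\|c\|.$$
By Gauss's lemma at each place, exact division by a monic element of $L[t]$ preserves $\mathcal O[t,z]$ and does not increase size.

Let $\xi_1,\xi_2,\dots$ be an $\mathbb F_q$-basis of $H^0(D_\infty)$. Divisors of large degree on a curve are normally generated. So each $c\in\mathcal O$ is a polynomial over $\mathbb F_q$ in the $\xi_i$ of degree at most $\|c\|$.

For $Q=q^\kappa$, write $\mathcal O^Q$ and $L^Q$ for the rings of $Q$-th powers. By étaleness, each $c\in\mathcal O$ has a unique expansion
$$c=\sum_{j<Q}u^jc_j\quad\text{with }c_j\in\mathcal O^Q,\qquad\text{and}\qquad\|c_j\|\ll Q(\|c\|+\kappa).\tag{3}$$
To see the bound, write each monomial in the $\xi_i$ as a $q$-th power of a monomial times one of finitely many monomials. This gives $c=\sum_{j<q}u^je_j^q$ with $\|e_j\|\le\|c\|+O(1)$. Then iterate $\kappa$ times.

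## 4. A zero estimate

Fix an $\mathbb F_q$-homomorphism $x_0:\mathcal O\to k$, with image $\mathbb F_{q^e}$, and put $u_0=x_0(u)$. By étaleness, $x_0$ lifts to an embedding $\mathcal O\subset\mathbb F_{q^e}[[\varpi]]$ with $u=u_0+\varpi$.

Let $\mathcal O'=k[\xi_1,\xi_2,\dots]\subset k[[\varpi]]$, a domain of dimension one. The *degree* of an element of $\mathcal O'[z]$ is the least total degree of a polynomial in the $\xi_i$ and $z_i$ that represents it.

**Proposition 10.** There is a constant $C$ with the following property. Let $D\ge2$, $|\ell|>D^C$ and $q^j>D^C$, and let $\theta\in k$ be a root of $\ell$. Let $P(Y,z)$ be a nonzero polynomial in $Y$ whose coefficients lie in $\mathcal O'[z]$ and have degree at most $D$. Then
$$P\big(u^{q^j},\widetilde F_j(\theta)\big)\ne0 .$$

*Proof.* We regard $k$ as an $A$-algebra through $t\mapsto\theta$.

*Step 1: a fundamental matrix.* Let $R=k[[\varpi]]\otimes_{\mathbb F_q}\mathbb F_\ell$, with $\sigma$ acting on the first factor. Modulo $\varpi$, there are only finitely many polynomials $\sigma^i(d)$ and $\sigma^i(t-T)$. So for large $\ell$ they are all units of $R$. By Hensel's lemma, $\varphi[\ell]$ and $b_\ell$ lie in $k[[\varpi]]$, and $\varphi[\ell]$ injects into $k$.

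Write $(\ell(X)-\ell(t))/(X-t)=\sum_i\ell_i(X)t^i$, and put
$$w(b)=\sum_i\varphi_{\ell_i}(b)\otimes t^i\in R .$$
The coefficient of $t^{\deg\ell-1}$ in $w(b)$ is $b$, and $(\varphi_t-t)w(b)=\varphi_\ell(b)$. By (2), the points $b\in\varphi[\ell]$ give solutions $W(b)$ of $\sigma W=MW$ with $c=0$, and $b_\ell$ gives one with $c=1$. For $b\in\varphi[\ell]$ and $\beta\in E$, we have $W(\beta b)=R_\beta W(b)$ in the first $r$ coordinates.

Let $b^{(1)},\dots,b^{(r)}\in\varphi[\ell]$ correspond to the basis of $\Lambda$, and set
$$U=S^{-1}\big(W(b^{(1)}),\dots,W(b^{(r)}),W(b_\ell)\big).$$
The upper left block commutes with $E$, so $U\in\mathbb M(R)$.

The matrix $U$ is invertible. Indeed, modulo $\varpi$ the $W(b)$ with $b\in\varphi[\ell]$ form an $\mathbb F_q$-space of dimension $r\deg\ell$, fixed by the bijective semilinear map $N^{-1}\sigma$. Fixed vectors of such a map that are independent over $\mathbb F_q$ are independent over $k$. So these vectors span $(k\otimes\mathbb F_\ell)^r$.

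By construction,
$$\sigma^i(U)=\widetilde F_iU,\qquad\gamma(U)=U\rho_\ell(\gamma)\quad(\gamma\in G_L).$$
Let $V=U(\theta)^{-1}\in G(k[[\varpi]])$. Let $\varsigma$ be the $k$-linear substitution $\varpi\mapsto\varpi^{q^e}$ on $\mathbb K=k((\varpi))$. It agrees with $\sigma^e$ on $L$. On $\mathbb K$, the map $\sigma^e$ is the composite of $\varsigma$ with the coefficientwise $q^e$-th power map, which is an automorphism fixing $L$. Hence $\sigma^e(U)=\varsigma(U)\alpha$ for some $\alpha\in G(\mathbb F_\ell)$, and so
$$\varsigma(V)=\alpha V\widetilde F_e(\theta)^{-1}.\tag{4}$$

*Step 2: reduction to an order of vanishing.* For $f\in\mathcal O'[z]$ put $\operatorname{ord}f=\operatorname{ord}_\varpi f(V)$. The order of an ideal is the least order of its elements.

Suppose that the proposition fails for $P$. After dividing by a power of $Y-u_0^{q^j}$, we may assume that $P(u_0^{q^j},z)\ne0$. We have
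$$\widetilde F_j(\theta)=(\sigma^jU)(\theta)\,V\equiv\alpha'V\pmod{\varpi^{q^j}}$$
for some $\alpha'\in G(k)$. Thus $f(z)=P(u_0^{q^j},\alpha'z)$ is nonzero, has degree at most $D$, and satisfies $\operatorname{ord}f\ge q^j$.

*Step 3: a stable prime ideal.* We first prove the following claim.

> If an ideal $I\subset\mathcal O'[z]$ has positive order and is generated in degree at most $D'$, where $D'\geq2$, then there is a prime $\mathfrak q\supset I$ with $\operatorname{ord}\mathfrak q\ge\operatorname{ord}I/D'^{O(1)}$. Moreover, $\mathfrak q$ is the radical of an ideal generated in degree $D'^{O(1)}$.

Present $\mathcal O'[z]$ as a quotient of the polynomial ring in the $\xi_i$ and $z_i$. By Bézout's inequality, the number and the degrees of the minimal primes $\mathfrak q_i$ of $I$ are $D'^{O(1)}$. An irreducible variety is cut out set-theoretically by equations of degree at most its own degree. Both facts are in [He].

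Choose $f_i\in\mathfrak q_i$ of least order. By the effective Nullstellensatz [Ko], a power of $\prod f_i$ with exponent $D'^{O(1)}$ lies in $I$. So $\operatorname{ord}I\le D'^{O(1)}\max_i\operatorname{ord}\mathfrak q_i$, which proves the claim.

Define a ring endomorphism of $\mathbb K[z]$ by
$$g^*(z)=(\varsigma g)\big(\alpha z\widetilde F_e(\theta)^{-1}\big).$$
By (4), $g^*(V)=\varsigma(g(V))$. The element $\Delta=(d\det F_e)(\theta)\in\mathcal O'$ has order $0$ and clears the denominators of $\widetilde F_e(\theta)^{-1}$. So if $g\in\mathcal O'[z]$ has degree at most $D'$, then $\Delta^{D'}g^*$ lies in $\mathcal O'[z]$, has degree $O(D')$, and has order at least $\operatorname{ord}g$. These bounds are uniform in $\theta$.

Apply the claim to $(f)$, obtaining $\mathfrak q=\sqrt{I'}$ with $I'$ generated in degree at most some $D'$. If one of these generators $g$ has $\Delta^{D'}g^*\notin\mathfrak q$, apply the claim to $I'+(\Delta^{D'}g^*)$. This ideal has order at least $\operatorname{ord}\mathfrak q$, and the resulting prime strictly contains $\mathfrak q$.

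Since $\dim\mathcal O'[z]=\nu+1$, the process stops after boundedly many steps. For $C$ large, it ends with a prime $\mathfrak q\ni f$ such that
$$\mathfrak q^*\subset\mathfrak q[1/\Delta],\qquad\operatorname{ord}\mathfrak q\ge q^j/D^{O(1)}>1 .$$
The only nonzero prime of $\mathcal O'$ of positive order contains $\varpi$, which has order $1$. Hence $\mathfrak q\cap\mathcal O'=0$. Also $\det z\notin\mathfrak q$, since $\det z$ has order $0$. Therefore $\mathfrak q\mathbb K[z]$ is stable under $*$ and contains no power of $\det z$.

*Step 4: monodromy.* Let $\mathcal J=\{g(zV):g\in\mathfrak q\mathbb K[z]\}$. By (4), this ideal is stable under $g\mapsto(\varsigma g)(\alpha z\alpha^{-1})$. Since $\alpha$ has finite order, $\mathcal J$ is stable under some positive power of $\varsigma$, acting on coefficients.

The fixed field of that power is $k$. It fixes the reduced echelon basis of each space $\{g\in\mathcal J:\deg_zg\le i\}$, so $\mathcal J$ is generated by elements of $k[z]$. By the Nullstellensatz, $\mathcal J$ has a zero $z_0\in G(k)$. In particular $f(z_0V)=0$.

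Apply $\operatorname{Gal}(L^{\rm sep}/Lk)$ to this identity. We find that the nonzero polynomial $z\mapsto f(z_0zV)$ vanishes on the image of that group under $\rho_\ell$. By Lemmas 5 and 6, the image has at least $|G(\mathbb F_\ell)|/n_0\gg|\ell|^\nu$ elements. But a nonzero polynomial of degree at most $D$ has at most $D|\ell|^{\nu-1}$ zeros in $\mathbb F_\ell^\nu$. So $|\ell|\ll D$, a contradiction for $C$ large. ∎

## 5. The auxiliary polynomial

Let $H$ be a sufficiently large power of $q$, and write $Q=H^3=q^\kappa$. Fix $s\in\operatorname{Gal}(L/K)$ and put $\omega=\sigma^\kappa s^{-1}$. This is an isomorphism $\mathcal O\to\mathcal O^Q$, which we apply to coefficients. Consider the matrix
$$\Xi=F_\kappa S\,z-\omega(S)$$
over $\mathcal O[t,z]$. Its last row is zero. Let $m_0=\prod_{\ell\in\Sigma}\ell$, and let $Z$ be the locus $\operatorname{rank}\Xi<r$ in $\operatorname{Spec}\mathcal O[t,z,1/(m_0\,\omega(d))]$.

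**Proposition 11.** There are $P_0,\dots,P_{B-1}\in\mathcal O[t,z]$, with $B\ll H$, such that:

1. $\deg_zP_j\ll H$, $\deg_tP_j\ll\kappa H$ and $\|P_j\|\le H^{O(1)}$;
2. no prime of $A$ divides all the $P_j$;
3. $\sum_ju^j\omega(P_j)$ vanishes on $Z$.

*Proof. Step 1: no nonzero element of $\mathcal O$ or of $A$ vanishes on a component of $Z$.*

The set $Z$ is defined by the maximal minors of an $r\times(r+1)$ matrix. So each component has codimension at most $2$ [EN], and hence dimension at least $\nu$.

Suppose that a component lies over an irreducible curve in $\operatorname{Spec}\mathcal O[t]$ on which a nonzero element of $\mathcal O$ or of $A$ vanishes. At the generic point of this curve, $m_0\,\omega(d)$ is nonzero. So is $\det(F_\kappa S)$: in the first case its leading coefficient is a unit, and in the second case it is coprime to every $\ell\notin\Sigma$.

By Lemma 7(b) with $J=\omega(S)^{-1}F_\kappa S$, the fibre of $Z$ over that generic point has dimension at most $\nu-2$. Every fibre of $Z$ has dimension at most $\nu-1$, because it omits the matrices with $h=0$. So the component has dimension at most $\nu-1$, a contradiction.

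*Step 2: two coprime equations.* Let $\Delta_0,\dots,\Delta_r$ be the maximal minors of the first $r$ rows of $\Xi$, with $\Delta_0$ the leftmost one. By Lemma 7(b) over $\overline{L(t)}$, their greatest common divisor in $L[t,z]$ is a polynomial $g\in L[t]$, which we take monic. Setting $h=0$ in $\Delta_0$ shows that $g\mid\omega(d)$. Put
$$f_1=\Delta_0/g,\qquad f_2=\sum_{i=1}^r\lambda^i\Delta_i/g .$$
The polynomial $f_1$ has at most $r+\deg d$ irreducible factors. Each of them divides $f_2$ for at most $r$ values of $\lambda\in L$. So $f_1$ and $f_2$ are coprime for some $\lambda=u^i$ with $i=O(1)$.

They lie in $\mathcal O[t,z]$, and have $z$-degree at most $r$, $t$-degree $O(\kappa)$ and size $O(Q)$. By Step 1, every element of $\mathcal O[t,z]\cap(f_1,f_2)L[t,z]$ vanishes on $Z$.

*Step 3: a dimension count.* Let $X_1,\dots,X_b$ be those variables among $t,z_1,\dots,z_\nu$ that occur in $f_1$ or $f_2$. Put $e_i=\max(\deg_{X_i}f_1,\deg_{X_i}f_2)$. Let $\mathcal V_j$ be the space of polynomials over $L$ of degree less than $je_i$ in each $X_i$. Then $\dim\mathcal V_j=j^b\prod e_i$.

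Consider the map
$$\mathcal V_{H-1}^2\to\mathcal V_H,\qquad(p_1,p_2)\mapsto p_1f_1+p_2f_2 .$$
By coprimality, every element of its kernel has the form $(p_3f_2,-p_3f_1)$ with $p_3\in\mathcal V_{H-2}$. So its image $\mathcal I$ has codimension at most
$$\big(H^b-2(H-1)^b+(H-2)^b\big)\prod e_i\le b^2H^{-2}\dim_L\mathcal V_H .$$
Since $[L:L^Q]=H^3$, the codimension of $\mathcal I$ over $L^Q$ is at most $b^2H\dim_L\mathcal V_H$.

Put $B=b^2H+1$, which is at most $Q$. The polynomials in $\mathcal V_H$ with coefficients in $\bigoplus_{j<B}u^jL^Q$ form an $L^Q$-space of dimension $B\dim_L\mathcal V_H$. This space therefore contains a nonzero element of $\mathcal I$.

*Step 4: sizes.* We have $\dim\mathcal V_H\le H^{O(1)}$. The subspace $\mathcal I$ is cut out by linear forms whose coefficients are minors of the matrix of the map above. These coefficients have size $H^{O(1)}$.

Expanding by (3) turns the problem of Step 3 into a homogeneous linear system over $\mathcal O^Q$, with $H^{O(1)}$ unknowns and coefficients of size $H^{O(1)}$. Cramer's rule gives a nonzero solution over $\mathcal O^Q$ of size $H^{O(1)}$. Write the resulting element of $\mathcal I$ as $\sum_{j<B}u^j\omega(P_j)$. It satisfies properties 1 and 3.

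Finally, divide the $P_j$ by their largest common monic divisor in $A$. Property 1 persists, property 3 persists by Step 1, and property 2 now holds. ∎

## 6. Proof of Theorem 4

The following lemma treats all moduli $\ell$ at once. It uses the fact that $\sigma$ fixes $\ell$.

**Lemma 12.** Let $0\neq\Phi\in\mathcal O[t]$. Let $\mathcal P$ be the set of maximal ideals $\mathfrak P$ of $\mathcal O$ for which some prime $\ell\in A$ divides $\Phi\bmod\mathfrak P$ but does not divide $\Phi$. Then
$$\sum_{\mathfrak P\in\mathcal P}\deg\mathfrak P\ll(1+\deg_t\Phi)\,\|\Phi\| .$$

*Proof.* For $0\ne\Psi\in L[t]$ put $\operatorname{ht}\Psi=-\sum_vv(\Psi)\deg v$, where $v(\Psi)$ is the least valuation of a coefficient. This height is nonnegative, additive on products, and zero on $L^\times$. Also $\operatorname{ht}\sigma\Psi=q\operatorname{ht}\Psi$ and $\operatorname{ht}\Phi\ll\|\Phi\|$.

Discard the zeros of the leading coefficient of $\Phi$, whose total degree is $O(\|\Phi\|)$. Let $\Phi_0$ be the monic scalar multiple of $\Phi$, and define monic polynomials
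$$\Phi_{i+1}=\gcd(\Phi_i,\sigma\Phi_i).$$
These are integral at the remaining primes. The sequence stabilizes at a $\sigma$-invariant divisor of $\Phi$, which lies in $A$.

Let $\mathfrak P\in\mathcal P$ be a remaining prime, with associated $\ell$. Modulo $\mathfrak P$, the prime $\ell$ divides $\Phi_0$ and is coprime to the final term. So for some $i$ it divides $\Phi_i$ but not $\Phi_{i+1}$ modulo $\mathfrak P$. Since $\sigma\ell=\ell$, it also divides $\sigma\Phi_i$ modulo $\mathfrak P$.

As $\ell$ is separable, one of its roots is not a root of $\Phi_{i+1}$ modulo $\mathfrak P$. Hence $\mathfrak P$ is a zero of
$$\operatorname{Res}_t\big(\Phi_i/\Phi_{i+1},\ \sigma\Phi_i/\Phi_{i+1}\big)\in L^\times .$$
Both polynomials here are monic of degree $\deg\Phi_i-\deg\Phi_{i+1}$. Their heights are at most $\operatorname{ht}\Phi$ and $q\operatorname{ht}\Phi$. So the polar divisor of the resultant, and hence its zero divisor, has degree at most
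$$(q+1)(\deg\Phi_i-\deg\Phi_{i+1})\operatorname{ht}\Phi .$$
Summing over $i$ proves the lemma. ∎

*Proof of Theorem 4.* Let $C_1$ be a large constant, and let $H$ be the largest power of $q$ with $H^{C_1}\le q^y$. We may assume that $H$ is large, since the theorem is trivial for bounded $y$. Write $H^3=q^\kappa$ and $n'=n-\kappa$.

For each $s\in\operatorname{Gal}(L/K)$ take the $P_j$ of Proposition 11, and let $D\ll H$ bound their $z$-degrees. Define
$$\Phi_s=d\cdot\sigma^{n'}(d)^{D+1}\sum_{j<B}u^{jq^{n'}}P_j\big(t,\widetilde F_{n'}\big).$$
The coordinates of $\widetilde F_{n'}$, multiplied by $\sigma^{n'}(d)$, lie in $\mathcal O[t]$ and have degree $O(n)$ and size $O(q^{n'})$. So $\Phi_s\in d\,\sigma^{n'}(d)\,\mathcal O[t]$, and for $C_1$ large
$$\deg_t\Phi_s\ll nH,\qquad\|\Phi_s\|\ll Hq^{n'}+H^{O(1)}\ll q^n/H^2.\tag{5}$$

*No $\ell$ with $\deg\ell\ge y$ divides $\Phi_s$.* By property 2, $\ell$ has a root $\theta$ with $\sum_jY^jP_j(\theta,z)\neq0$. The coefficients of this polynomial have degree $H^{O(1)}$ in the sense of §4. For $C_1$ large, Proposition 10 applies with $j=n'$. The factors $d(\theta)$ and $\sigma^{n'}(d)(\theta)$ are nonzero, so $\Phi_s(\theta)\ne0$.

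*Large prime factors of the index divide a reduction of some $\Phi_s$.* Suppose that $\ell$, with $\deg\ell\geq y$, divides the index of $a$ at a prime $\mathfrak p$ of degree $n$. Apart from $O(1)$ primes $\mathfrak p$, there is a maximal ideal $\mathfrak P$ of $\mathcal O$ above $\mathfrak p$. Choose an $\mathbb F_q$-homomorphism $x:\mathcal O\to k$ with kernel $\mathfrak P$.

A Frobenius element $s\in\operatorname{Gal}(L/K)$ at $\mathfrak P$ satisfies $x\sigma^n=xs$. Put $x'=x\sigma^{n'}$. Then $x'\omega=x$.

Let $\theta$ be any root of $\ell$. If $d\,\sigma^{n'}(d)$ vanishes at $(x,\theta)$, then so does $\Phi_s$. Otherwise put $z=\widetilde F_{n'}(x,\theta)$. Since $F_n=\sigma^{n'}(F_\kappa)F_{n'}$, we have
$$\Xi(x',\theta,z)=\big(F_n(x,\theta)-1\big)S(x,\theta).$$
By Lemma 8, the point $(x',\theta,z)$ lies in $Z$. Property 3 gives
$$0=\sum_jx'(u)^j(\omega P_j)(x',\theta,z)=\sum_jx(u)^{jq^{n'}}P_j(x,\theta,z).$$
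So $\Phi_s(x,\theta)=0$ in both cases. This holds for every root of $\ell$, so $\ell$ divides $\Phi_s\bmod\mathfrak P$.

Apply Lemma 12 to each $\Phi_s$. Since $\deg\mathfrak P\ge n$, the bounds (5) show that the number of primes $\mathfrak p$ in question is
$$\ll\frac1n\cdot nH\cdot\frac{q^n}{H^2}=\frac{q^n}{H}\ll q^{n-y/C_1}.\qquad∎$$

## 7. Proofs of Theorems 1–3

Let $\mathfrak p$ be a good prime, let $\bar\varphi$ be the reduction of $\varphi$, and let $\mathrm{Fr}$ be the Frobenius of $\overline{\mathbb F}_{\mathfrak p}$ over $\mathbb F_{\mathfrak p}$. Both $\mathrm{Fr}-1$ and $\bar\varphi_\ell$ are surjective on $\overline{\mathbb F}_{\mathfrak p}$. So the snake lemma gives, for every $\ell$,
$$\varphi(\mathbb F_{\mathfrak p})/(\Gamma_{\mathfrak p}+\ell\varphi(\mathbb F_{\mathfrak p}))\cong\bar\varphi[\ell]/(\mathrm{Fr}-1)\bar\varphi_\ell^{-1}(\Gamma_{\mathfrak p}).\tag{6}$$
Let $i(\mathfrak p)$ be the product of the $\ell$ for which (6) is nonzero. Then $\deg i(\mathfrak p)\le\deg\mathfrak p$, and $\mathfrak p$ is primitive exactly when $i(\mathfrak p)=1$.

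If $m$ is squarefree and $m(T)$ is a unit at $\mathfrak p$, then $K_m/K$ is unramified at $\mathfrak p$. In that case $m\mid i(\mathfrak p)$ if and only if $\operatorname{Frob}_{\mathfrak p}\in\mathcal B_m$.

**Lemma 13.** There is a constant $C_2$ such that, for squarefree $m$,
$$\#\{\mathfrak p:\deg\mathfrak p=n,\ m\mid i(\mathfrak p)\}=\Pr\nolimits_n(\mathcal B_m)\,\pi_K(n)+O(|m|^{C_2}q^{n/2}).$$

*Proof.* For a union of conjugacy classes in a Galois extension $K'/K$ of genus $g'$, the effective Chebotarev theorem has error $O([K':K](1+g')q^{n/2})$ [FJ, Proposition 6.4.8]. The function $m(T)$ has $O(\deg m)$ zeros. So it suffices to bound the degree and the genus of $K_m$ by $|m|^{O(1)}$.

The field $K_m$ is obtained by adjoining $O(1)$ roots of polynomials $\varphi_m(X)-c$, where $c$ is $0$ or one of a fixed set of generators of $\Gamma$. These polynomials have degree $|m|^r$, height $O(|m|^r)$ and constant derivative $m(T)$. This bounds the degree.

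At each place, scale $X$ so that the polynomial becomes monic and integral, and bound the local different by its derivative. Summing over places with the product formula shows that the different of $K_m/K$ has degree $O([K_m:K]\,|m|^{2r})$. The Riemann–Hurwitz formula now bounds the genus. ∎

*Proof of Theorem 1.* Absolute convergence follows from Lemma 7(a). Periodicity and the value of the mean follow from Lemma 5.

Put $y=n/(4C_2+4)$. Lemmas 7(a) and 13 give
$$\sum_{\deg\mathfrak p=n}\ \sum_{\substack{m\mid i(\mathfrak p)\\\deg m\le y}}\mu(m)=\delta(n)\pi_K(n)+O\big(q^{n-y/2}+q^{3n/4}\big).$$
When $\deg i(\mathfrak p)\le y$, the inner sum is the indicator function of primitivity. By the divisor bound, it is always $O_\varepsilon(q^{\varepsilon n})$.

If $\deg i(\mathfrak p)>y$, there are two possibilities.

* Some prime factor of $i(\mathfrak p)$ has degree greater than $y/2$. That factor divides the index of $a$. By Theorem 4, there are $O(q^{n-\eta_0y/2})$ such $\mathfrak p$.
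* Otherwise $i(\mathfrak p)$ has a divisor $m$ with $y/2<\deg m\le y$. By Lemmas 7(a) and 13, there are $O(q^{n-y/4}+q^{3n/4})$ such $\mathfrak p$.

Taking $\varepsilon$ small proves the asymptotic formula. The Dirichlet density is the mean of $\delta(n)$, which is $\delta$. ∎

*Proof of Theorem 3.* The torsion of $\varphi(K)$ is finite, so there is a non-torsion point $a\in K$. Let $i(\mathfrak p)$ now be the product of the $\ell$ with $\dim_{\mathbb F_\ell}\varphi(\mathbb F_{\mathfrak p})/\ell\varphi(\mathbb F_{\mathfrak p})\ge2$. By (6) for the zero submodule, this condition is detected by the sets in Theorem 3.

Those sets are contained in the sets $\mathcal B_\ell$ for $Aa$, and every prime factor of $i(\mathfrak p)$ divides the index of $a$. So the preceding proof applies unchanged. ∎

*Proof of Theorem 2.* (a) If $\delta>0$, there are infinitely many primitive primes by Theorem 1. If there are infinitely many, one of them lies above no prime of $\Sigma$, and its Frobenius elements avoid $\bigcup_{\ell\in\Sigma}\mathcal B_\ell$.

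Suppose now that the open set $\mathcal U=G_K\setminus\bigcup_{\ell\in\Sigma}\mathcal B_\ell$ is nonempty. By inclusion–exclusion, $\delta=\Pr(\mathcal G)$, where $\mathcal G=G_K\setminus\bigcup_\ell\mathcal B_\ell$.

Let $\ell\notin\Sigma$ and $c\in\mathbb F_\ell^\times$. By (1), some element of $G_L$ acts as $c^{1/p}$ on $\varphi[\ell]$ and trivially on every other $\varphi[\ell']$. Let $\gamma_{\ell,c}$ be its $p$-th power. Then $\gamma_{\ell,c}$ acts as $c$ on $\varphi[\ell]$. It acts trivially on $\varphi_{\ell'}^{-1}(\Gamma)$ for every $\ell'\neq\ell$, because translations have order dividing $p$.

Given $\gamma\in G_K$, we can choose $c$ so that $c\gamma$ has no eigenvalue $1$ on $\varphi[\ell]$, since $|\ell|-1>r$. Then $\gamma_{\ell,c}\gamma\notin\mathcal B_\ell$, and membership in the other $\mathcal B_{\ell'}$ is unchanged.

By Lemma 7(a) and the Borel–Cantelli lemma, almost every $\gamma\in\mathcal U$ lies in only finitely many $\mathcal B_\ell$. So countably many translates of $\mathcal G$ cover almost all of $\mathcal U$. Hence $\delta>0$.

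(b) Fix a place of $K^{\rm sep}$ above $\mathfrak p$, and let $V^0$ be the kernel of reduction on $\varphi[\ell]$. Since $v_{\mathfrak p}(\ell(T))=1$, the nonzero elements of $V^0$ are the roots of an Eisenstein polynomial over $K_{\mathfrak p}$. So inertia permutes them transitively.

The mean number of nonzero vectors of $V^0$ fixed by a lift of Frobenius is therefore $1$. For each lift, this number is either $0$ or at least $|\ell|-1\ge2$. Hence some lift $\gamma$ fixes no nonzero vector of $V^0$, and then $(\gamma-1)V^0=V^0$.

By (6) and primitivity, $(\gamma-1)\varphi_\ell^{-1}(\Gamma)$ maps onto $\varphi[\ell]/V^0=\bar\varphi[\ell]$. So $\gamma\notin\mathcal B_\ell$. For $\ell'\neq\ell$, (6) gives $\gamma\notin\mathcal B_{\ell'}$ directly. Part (a) now shows that $\delta>0$. ∎
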